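# Universality with relative error for hermitian random matrices in an external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The measure $\exp(-N\operatorname{tr}(V(M)-MA))$ is studied for any confining polynomial $V$ and any bounded source $A$, with no hypothesis on the number of cuts or on critical points. In the bulk, the kernel is shown to be a sine kernel plus four oscillating terms with bounded analytic amplitudes, up to an exponentially small error. It follows that every configuration of $n$ levels in a window of $L$ mean spacings, however improbable, has the probability density given by the sine process, with relative error $O((1+L+n)^2/N)$ for $L+n\le c\sqrt N$. In particular the level-spacing law, tail included, is universal up to $o(\sqrt N)$ spacings, and this range is optimal. In total variation, universality holds on windows of $o(N)$ spacings.

## 1. Introduction.

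Universality of level statistics is usually stated as a limit: an event involving a few neighboring levels has a probability which converges to that of the sine process. Such a statement leaves out all events whose probability tends to zero, such as long gaps, near degeneracies or overcrowding. It also gives no information on the number of levels over which the universal description holds. We shall settle both points for matrices coupled to an external field.

We consider hermitian $N\times N$ matrices with the measure
$$Z^{-1}\exp\big(-N\operatorname{tr}V(M)+N\operatorname{tr}MA\big)\,d^{N^2}\!M ,\tag{1.1}$$
where $V$ is a real polynomial of even degree $d\ge2$ with positive leading coefficient, and $A$ is hermitian with $\|A\|\le a$. The correlation functions of the eigenvalues are determinants, $R_n=\det K(\lambda_i,\lambda_j)$ [1]. The complete statistics in an interval $I$ are given by the Janossy densities
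$$J^I(u_1,\dots,u_n)=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{I^m}R_{n+m}(u_1,\dots,u_n,v_1,\dots,v_m)\,d^mv .\tag{1.2}$$
This is the probability density that the levels in $I$ are exactly $u_1,\dots,u_n$. We write $J^I_{\sin}$ for the same quantity built on the kernel
$$S(u,v)=\frac{\sin\pi(u-v)}{\pi(u-v)}.$$
The universal level-spacing density is $P(s)=J_{\sin}^{[0,s]}(0,s)$.

Zinn-Justin [1] obtained the convergence of the rescaled kernel to $S$, at distances of order $1/N$, by a formal saddle point analysis. The gaussian case is due to Brézin and Hikami [2], with proofs by Johansson [3] and T. Shcherbina [4]. For other potentials, the rigorous work on sources of full rank that we know of concerns two distinct eigenvalues [5], equispaced eigenvalues [6], or perturbative interactions [7].

More is known when $A=0$. The kernel is then controlled at all distances [8, 9], and gaps of order $\sqrt{\log N}$ spacings are understood through the study of the largest gap [10]. Much longer gaps can be computed in the circular ensemble, where their probability is a Toeplitz determinant [11]. We are not aware of a relative error estimate valid for all configurations in such long windows, even for $A=0$.

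In the statements below, $\kappa>0$ is arbitrary and $N\ge N_0$. The positive constants $c,C,\delta,N_0$ depend only on $V$, $a$ and $\kappa$.

**Theorem 1.** *There are a real function $U$ and a probability density $\rho$, depending on $N$ and $A$, with the following properties. The support of $\rho$ is bounded and $\rho$ is $\frac13$-Hölder, uniformly in $N$ and $A$. Let $\theta(x)=\int_{-\infty}^x\rho$. If $\rho(x_0),\rho(y_0)\ge\kappa$, then $U$ and $\theta$ are analytic in the discs of radius $\delta$ around $x_0$ and $y_0$, and for $x$, $y$ in these discs*
$$e^{-NU(x)}K(x,y)e^{NU(y)}=\frac{\sin\pi N(\theta(x)-\theta(y))}{\pi(x-y)}+\sum_{\epsilon,\epsilon'=\pm}b_{\epsilon\epsilon'}(x,y)\,e^{i\pi N(\epsilon\theta(x)-\epsilon'\theta(y))}+O(e^{-cN}),\tag{1.3}$$
*where the $b_{\epsilon\epsilon'}$ are analytic and bounded by $C$.*

In particular $K(x,x)=N\rho(x)+O(1)$, so $\rho$ is the smooth part of the density of levels. The region $\rho<\kappa$ carries only a mass $O(\kappa)$. No large $N$ limit of $A$ is assumed. When the mean spectral measure of $M$ converges, as is supposed in [1], $\rho$ converges uniformly to the density of the limit.

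Now fix $x_0$ with $\rho(x_0)\ge\kappa$ and unfold the levels by $u=N(\theta(\lambda)-\theta(x_0))$. Let $I\ni0$ be a closed interval of length $L>0$, and let $J_N^I$ be the Janossy densities of the unfolded levels.

**Theorem 2.**

*(a) If $1+L+n\le c\sqrt N$, then for all distinct $u_1,\dots,u_n\in I$,*
$$\left|\frac{J_N^I(u_1,\dots,u_n)}{J^I_{\sin}(u_1,\dots,u_n)}-1\right|\le C\,\frac{(1+L+n)^2}{N}.\tag{1.4}$$

*(b) If $L\le cN$, the total variation distance between the unfolded levels in $I$ and the sine process in $I$ is at most $CL/N$.*

*(c) The scale $\sqrt N$ in (a) is optimal. At the center of the gaussian ensemble with $N$ even, the ratio in (1.4) for $n=0$ tends to $0$ whenever $\sqrt N\ll L\ll N$.*

Taking $n=2$ in (a), the density $P_N(s)$ of the unfolded distance from a level at $x_0$ to the next level satisfies
$$P_N(s)=P(s)\Big(1+O\Big(\frac{1+s^2}{N}\Big)\Big),\qquad 0<s\le c\sqrt N .\tag{1.5}$$
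Taking $n=0$ and using the large gap formula for the sine process [11], we get for $1\le L\le c\sqrt N$
$$\log\operatorname{Prob}(\text{no level in }I)=-\frac{\pi^2L^2}{8}-\frac14\log\frac{\pi L}{2}+\frac{\log2}{12}+3\zeta'(-1)+O\Big(\frac1L+\frac{L^2}N\Big).\tag{1.6}$$
Thus even the Widom–Dyson constant is independent of $V$ and $A$, for probabilities as small as $e^{-o(N)}$.

In section 2 we express $K$ through ratios of characteristic polynomials. In section 3 we write $M$, up to an exponentially small error, as a random matrix $X$ plus an independent gaussian matrix, and show that $X$ has bounded fluctuations. Section 4 contains the saddle point analysis, which proves Theorem 1; its four saddle points are those anticipated in [1].

Theorem 2 is proved in section 5. Ordinary perturbation theory of Fredholm determinants would stop at $L\sim\log N$, since $1-S$ on $I$ has an inverse of norm about $e^{\pi L}$. We shall see that on the particular terms which occur in (1.3), this inverse costs only a power of $L$. Two auxiliary bounds are proved in the appendices.

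## 2. The kernel and ratios of characteristic polynomials.

### 2.1. Definition of the kernel and rough bounds.

The eigenvalues have a density $p(\lambda)\propto\Delta(\lambda)^2\,\mathcal I(\lambda)\,e^{-N\sum V(\lambda_i)}$, where $\Delta$ is the Vandermonde determinant and
$$\mathcal I(\lambda)=\int_{U(N)}e^{N\operatorname{tr}A\Omega\operatorname{diag}(\lambda)\Omega^\dagger}d\Omega .$$
If the eigenvalues $a_l$ of $A$ are distinct, the Harish-Chandra–Itzykson–Zuber formula gives $p\propto\Delta(\lambda)\det\varphi_l(\lambda_i)$ with $\varphi_l(x)=e^{N(a_lx-V(x))}$. A density of this form is called a polynomial ensemble.

We take $K(x,y)=\sum_lQ_l(x)\varphi_l(y)$, where the $Q_l$ are the polynomials of degree $<N$ dual to the $\varphi_l$. Equivalently [1],
$$K(x,y)=N\int p(y,\lambda_2,\dots,\lambda_N)\prod_{j\ge2}\frac{x-\lambda_j}{y-\lambda_j}\,d\lambda_j .\tag{2.1}$$
This formula, like all the identities below, extends to coinciding $a_l$ by continuity.

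For complex $y$ and $s\in[-1,1]$ we have $|\mathcal I(y,\lambda_2,\dots)|\le e^{Na(|y|+1)}\mathcal I(s,\lambda_2,\dots)$. By Jensen's inequality,
$$\int_{-1}^1\prod_j(s-\lambda_j)^2ds\ge c^N\prod_j(1+|\lambda_j|)^2.$$
Comparing the integrand of (2.1) with $\int_{-1}^1p(s,\lambda_2,\dots)\,ds$, we find for all complex $x,y$
$$|K(x,y)|\le C^N(1+|x|)^N(1+|y|)^N e^{N(a|y|-\operatorname{Re}V(y))}.\tag{2.2}$$
Since $K(x,x)$ is the density of levels, it follows that
$$\operatorname{Prob}(\|M\|>r)\le e^{-cr^2N}\quad(r\ge C),\qquad \mathbb E(1+\|M\|)^{2N}\le C^N.\tag{2.3}$$

Set $D(x,y)=\det(x-M)/\det(y-M)$. Decomposing $D$ into partial fractions in $y$ gives
$$\mathbb E\,\frac{D(x,y)-1}{x-y}=\int\frac{K(x,s)}{y-s}\,ds,\qquad y\notin\mathbb R .\tag{2.4}$$

### 2.2. A bilinear identity.

For any random matrix, write $D_{ij}=D(x_i,y_j)$ and
$$\begin{aligned}\Xi={}&(x_1-x_2)(y_2-y_1)\,\mathbb E[D_{11}D_{22}]-(x_1-y_2)(x_2-y_1)\,\mathbb ED_{11}\,\mathbb ED_{22}\\&+(x_1-y_1)(x_2-y_2)\,\mathbb ED_{12}\,\mathbb ED_{21}.\end{aligned}\tag{2.5}$$
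In every polynomial ensemble $\Xi=0$. This is the $2\times2$ case of the Fyodorov–Strahov formula, extended to these ensembles in [12].

We need two consequences. Let $x,y$ lie in the upper half plane, and put
$$\sigma=\frac{|x-\bar y|^2}{4\operatorname{Im}x\operatorname{Im}y},\qquad T(x)=\operatorname{tr}(x-M)^{-1}.$$
The choice $(x_1,y_1,x_2,y_2)=(x,y,\bar x,\bar y)$ gives
$$\mathbb E|D(x,y)|^2=\sigma|\mathbb ED(x,y)|^2-(\sigma-1)|\mathbb ED(x,\bar y)|^2\le\sigma|\mathbb ED(x,y)|^2.\tag{2.6}$$
The coefficient of $\varepsilon\varepsilon'$ at $(x+\varepsilon,x,y+\varepsilon',y)$ gives, for all non-real $x,y$,
$$\mathbb ED(x,y)\,\mathbb ED(y,x)=1+(x-y)^2\big(\mathbb E[T(x)T(y)]-\mathbb ET(x)\,\mathbb ET(y)\big).\tag{2.7}$$

At $y=\bar x$ the left side of (2.7) is non-negative. Hence $\mathbb E|T(x)-\mathbb ET(x)|^2\le(2\operatorname{Im}x)^{-2}$, a bound of a type familiar for $A=0$ [13]. By the Cauchy–Schwarz inequality, (2.7) then has modulus at most $\sigma$ in the upper half plane. With (2.6) this yields
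$$\mathbb E|D(x,y)|^2\;\mathbb E|D(x,y)|^{-2}\le\sigma^4 .\tag{2.8}$$

Multiplying the measure by $e^{s\operatorname{Re}T(x)}$ or $e^{s\operatorname{Im}T(x)}$, with $s$ real, gives another polynomial ensemble. The variance bound therefore controls the second derivative of the logarithm of the Laplace transform for all $s$, and
$$\operatorname{Prob}\big(|T(x)-\mathbb ET(x)|>w\big)\le4e^{-w^2(\operatorname{Im}x)^2}.\tag{2.9}$$

## 3. Extraction of a gaussian component.

Let $W$ be the gaussian matrix with weight $e^{-N\operatorname{tr}W^2/2}$. Let $r$ be a large integer and put $t=r^{-d-3}$. In this section $c$, $c_0$ and $C$ do not depend on $r$ unless we say so, and $N$ is large in terms of $r$.

### 3.1. The backward heat flow.

Running the heat flow backwards is an idea used for Wigner matrices in [14]. Here we apply it to the logarithm of the density, for a time independent of $N$.

**Lemma 1.** *There is a random hermitian matrix $X$, independent of $W$, with the following properties.*

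1. *$\|X\|\le r$.*
2. *The laws of $M$ and $X+\sqrt t\,W$ differ by at most $e^{-c_0r^2N}$ in total variation.*
3. *Let $\nu$ be the mean spectral measure of $X$ and $g(z)=\int\log(z-s)\,d\nu(s)$. For every value of $X$, we have $|\det(z-X)e^{-Ng(z)}|=e^{o(N)}$, uniformly for $z$ outside any fixed neighborhood of $[-r,r]$.*

*Proof.* Consider the formal series
$$\sum_{k\ge0}\tau^kF_k(Y)=\log\mathbb E\,e^{-N\operatorname{tr}V(Y+\sqrt\tau W)}.$$
It solves $\partial_\tau F=\frac1{2N}(\nabla^2F+\nabla F\cdot\nabla F)$, where $\nabla$ refers to the metric $\operatorname{tr}Y^2$. We show in appendix 1 that, for complex $Y$ with $\|Y\|\le2r$ and for $k\le r^2N$,
$$N^{-2}|F_k(Y)|+N^{-1}\|\nabla F_k(Y)\|\le(Cr^{d+2})^{k+1}.\tag{3.1}$$

Let $F(\tau,Y)$ be the sum truncated at $k=r^2N$. It satisfies the equation up to terms of order at least $r^2N$ in $\tau$. For $|\tau|\le t$ and $\|Y\|\le3r/2$, (3.1) and Cauchy's estimates bound these terms by $(Nr)^C(C/r)^{r^2N}\le e^{-r^2N}$.

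The source is inserted by a Galilean transformation:
$$f_\tau(Y)=Z^{-1}\exp\Big(N\operatorname{tr}\big(AY+\tfrac\tau2A^2\big)+F(\tau,Y+\tau A)\Big).$$
Then $f_0$ is the density (1.1). For $|\tau|\le t$ and hermitian $Y$ with $\|Y\|\le r$,
$$\Big|\Big(\partial_\tau-\frac{\nabla^2}{2N}\Big)f_\tau\Big|\le e^{-r^2N}f_\tau,\qquad \frac tN\|\nabla\log f_\tau\|\le\frac Cr .\tag{3.2}$$

Let $\mathbb Q$ be the measure of Brownian paths $(Y_s)_{0\le s\le t}$ with generator $\nabla^2/2N$ and Lebesgue initial distribution. It is invariant under time reversal. We compare two measures on paths:

- $\mathbb P_1$, the diffusion started from (1.1) with drift $N^{-1}\nabla\log f_{-s}$, stopped when $\|Y_s\|\ge r$;
- $\mathbb P_2=f_{-t}(Y_t)\,1_{\|Y_t\|\le r/2}\,\mathbb Q$.

Let $\mathcal E$ be the event that $\|Y_t\|\le r/2$ and $\sup_s\|Y_s\|<r$. By the formulae of Girsanov and Itô, together with (3.2), $d\mathbb P_1/d\mathbb P_2=1+O(e^{-r^2N})$ on $\mathcal E$.

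The complement of $\mathcal E$ has $\mathbb P_1$-probability at most $e^{-cr^2N}$. This follows from (2.3), the bound on the drift, and the gaussian tail of the norm of matrix Brownian motion. By time reversal, the complement also carries a fraction at most $e^{-cr^2N}$ of the mass of $\mathbb P_2$. So $\mathbb P_1$ and the normalized $\mathbb P_2$ differ by $O(e^{-cr^2N})$. Under the latter, $Y_0=Y_t+\sqrt t\,W$ with $W$ independent of $Y_t$. Thus $X=Y_t$ has properties 1 and 2.

To obtain property 3 we discard some values of $X$. Apply (2.9) at the points $z_k=i+1/k$, $k\le N$, with $w=N^{3/4}$, both to $M$ and to $X+\sqrt t\,W$ at fixed $X$. By property 2, outside a set of $X$ of probability $O(Ne^{-c_0r^2N})$,
$$\big|\mathbb E_W\operatorname{tr}(z_k-X-\sqrt t\,W)^{-1}-\mathbb ET(z_k)\big|\le2N^{3/4}\qquad(k\le N).$$
We condition $X$ on this event and decrease $c_0$.

By Pastur's theorem [15], the first term divided by $N$ is, up to $o(1)$, the Cauchy transform of $\mu_X\boxplus\mathrm{sc}_t$. Here $\mu_X$ is the spectral measure of $X$, $\mathrm{sc}_t$ is the semicircle law of variance $t$, and $\boxplus$ is free convolution. The map $\mu\mapsto\mu\boxplus\mathrm{sc}_t$ is continuous and injective on the compact set of probability measures on $[-r,r]$. The remaining $\mu_X$ therefore form a set of diameter $o(1)$ for the weak topology, uniformly in $A$. This gives property 3. ∎

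### 3.2. Fluctuations of $X$.

Let $D_X$ be the ratio of characteristic polynomials of $X$, and set
$$\hat D(z,w)=D_X(z,w)\,e^{-N(g(z)-g(w))}.$$
We need to improve $e^{o(N)}$ to $O(1)$. Although $X$ is not known to be a polynomial ensemble, it inherits the bilinear identity with sufficient accuracy.

**Lemma 2.** *If $r$ is large enough, $\mathbb E|\hat D(z,w)|^2$ is bounded, uniformly in $N$ and $A$, for $z,w$ in any compact subset of $\mathbb C\setminus\mathbb R$.*

*Proof.* On symmetric polynomials of the eigenvalues, define
$$\mathcal L(q)=\mathbb E\,\tilde q(M),\qquad \tilde q(Y)=e^{-t\nabla^2/2N}q(Y)=\mathbb E\,q(Y+i\sqrt t\,W).$$
On such functions $\nabla^2=\Delta^{-1}\circ\sum_i\partial_i^2\circ\Delta$. For a Schur polynomial, Andréief's formula therefore gives
$$\mathcal L(s_\mu)=\text{const}\cdot\det\Big(\int h_{\mu_j+N-j}\,\varphi_l\Big)_{j,l},\qquad h_k=e^{-t\partial^2/2N}x^k .$$

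These are the maximal minors of an $\infty\times N$ matrix, and $\mathcal L(1)=1$. After the top block is reduced to the identity by column operations, each minor becomes the determinant of the values of $\mathcal L$ on the hooks of $\mu$. In other words $\mathcal L$ preserves Giambelli's formula. By [16, Claim I], any such functional satisfies $\Xi=0$ as a formal series in the $1/x_i$ and $1/y_j$.

Take $r^2\le|x_i|,|y_j|\le2r^2$. Let $\Xi_X(s)$ be the expression (2.5) with $D_{ij}$ replaced by $\det(1-sX/x_i)/\det(1-sX/y_j)$. The coefficient of $s^k$ in one of these ratios, or in a product of two, is a symmetric polynomial $q$ with $|q(Y)|\le9^N\|Y\|^k$ for all complex $Y$.

We have $\mathbb Eq(X)=\mathbb E\tilde q(X+\sqrt t\,W)$. For $k\le N$, Lemma 1, (2.3) and the Cauchy–Schwarz inequality give
$$|\mathbb Eq(X)-\mathcal L(q)|\le(Cr)^Ne^{-c_0r^2N/2}.$$
The Taylor coefficients of $\Xi_X(s)$ up to order $N$ are thus at most $r^{CN}e^{-c_0r^2N/2}$. The higher ones are controlled by the bound $|\Xi_X(s)|\le C^N$ on $|s|\le r/2$. Hence $|\Xi_X(1)|\le(C/r)^N$.

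Now let $\hat\Xi$ be (2.5) with $\hat D$ in place of $D$. It is analytic on the connected set $(\mathbb C\setminus[-r,r])^4$, and at most $e^{o(N)}$ on compact subsets by Lemma 1. On the region just considered, $|\hat\Xi|\le16^N|\Xi_X(1)|\le e^{-N}$ if $r$ is large. The two-constants theorem, applied in each variable in turn, gives $|\hat\Xi|\le e^{-c'N}$ on every compact set, with $c'>0$ depending on the set and on $r$.

Consequently the inequality (2.6) holds for $X$ up to a factor $1+o(1)$. Equation (2.7) holds up to an additive $o(1)$, by Cauchy's estimate on $|\varepsilon|=|\varepsilon'|=1/N$. So (2.8) holds for $X$ with $2\sigma^4$ on the right.

The product in (2.8) is unchanged when $D_X$ is replaced by $\hat D$. Since $\mathbb E\log|\hat D|=0$, Jensen's inequality gives $\mathbb E|\hat D|^{-2}\ge1$, and so $\mathbb E|\hat D|^2\le2\sigma^4$. Finally, $|\hat D|$ does not change when $z$ or $w$ is conjugated. ∎

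### 3.3. Comparison of the kernels.

At fixed $X$, the kernel (2.1) of $X+\sqrt t\,W$ is a double contour integral [2, 3]. Its average over $X$ is
$$\tilde K(x,y)=\frac{N}{(2\pi i)^2t}\int_\Gamma dz\oint_\Sigma dw\;e^{\frac N{2t}[(z-x)^2-(w-y)^2]}\,\frac{\mathbb ED_X(z,w)}{z-w}.\tag{3.3}$$
Here $\Sigma$ encircles $[-r,r]$ counterclockwise, and $\Gamma$ is an upward vertical line which does not meet $\Sigma$. We claim that, for $r$ large,
$$|K(x,y)-\tilde K(x,y)|\le e^{-c_0r^2N/8}\qquad(|x|,|y|\le3r,\ |\operatorname{Im}y|\le t/2).\tag{3.4}$$

In (3.3) we may replace $D_X$ by $D_X-1$, which removes the pole at $z=w$. Take $\Gamma$ through $x$, and $\Sigma$ at distance $t$ from $[-r,r]$. This shows that the integral of $|\tilde K(x,\cdot)|$ along any horizontal line with $|\operatorname{Im}y|\le2t$ is at most $r^{CN}$. The same holds for $K$ by (2.2). Hence the function
$$e(y)=\int\frac{K(x,s)-\tilde K(x,s)}{y-s}\,ds$$
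continues from the upper half plane to $\operatorname{Im}y\ge-t$, with $|e|\le r^{CN}$.

For $\operatorname{Im}y\ge t$ and $|y|\le4r$, the quantity averaged in (2.4) is at most $r^{CN}$ for every hermitian matrix, because $|D-1|\le(1+|x-y|/t)^N-1$. By Lemma 1, $|e(y)|\le r^{CN}e^{-c_0r^2N}$ there.

Apply the three circles theorem with centers at height $2t$ and radii $t$, $5t/2$, $3t$. It gives $|e(y)|\le r^{CN}e^{-c_0r^2N/7}$ in the region of (3.4). The continuation from the lower half plane obeys the same bound, and the two continuations differ by $\pm2\pi i(K-\tilde K)$. This proves (3.4).

## 4. Large $N$ asymptotics of the kernel.

### 4.1. Saddle point equation and analytic structure.

Put
$$\phi_x(z)=\frac{(z-x)^2}{2t}+g(z),\qquad H(z)=z+tg'(z).$$
The saddle point equation for (3.3) is $H(z)=x$. Its solutions were described by Biane [17]. Let
$$\eta(\xi)=\inf\Big\{\eta\ge0:\ \int\frac{d\nu(s)}{(\xi-s)^2+\eta^2}\le\frac1t\Big\}.$$
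Then $\xi\mapsto x=H(\xi+i\eta(\xi))$ is an increasing homeomorphism of $\mathbb R$, and $\nu\boxplus\mathrm{sc}_t$ has the continuous density $\rho(x)=\eta(\xi)/\pi t$. This is the density of Theorem 1.

Where $\rho(x)>0$ there are two saddle points, $\omega_\pm(x)=\xi\mp i\eta(\xi)$. Write $\Phi_\pm(x)=\phi_x(\omega_\pm(x))$ and $U=(\Phi_++\Phi_-)/2$. Then
$$\Phi_\pm'=(x-\omega_\pm)/t=U'\pm i\pi\rho .\tag{4.1}$$

From $\int|\omega_\pm-s|^{-2}d\nu=1/t$ we get $|\omega_\pm-x|^2\le t$ and $\frac12\log t\le\operatorname{Re}g(\omega_\pm)\le\log3r$. So $|U|\le C\log r$, with $C$ independent of $r$. We now fix $r$ so large that the error in (3.4), multiplied by $e^{2N(C\log r+1)}$, is at most $e^{-N}$. It then suffices to prove (1.3) for $\tilde K$. From here on constants may depend on $r$ and $\kappa$.

For $z=\xi+i\eta$,
$$\operatorname{Re}H'(z)=1-t\int\frac{d\nu}{|z-s|^2}+2t\eta^2\int\frac{d\nu}{|z-s|^4}.\tag{4.2}$$
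At the saddle points this is at least $2\eta^2/t=2\pi^2t\rho(x)^2$. Since $\omega_\pm'=1/H'(\omega_\pm)$, the function $\rho^3$ is uniformly Lipschitz, which is the Hölder bound. By Lemma 1 and Pastur's theorem, the difference between $\rho\,dx$ and the mean spectral measure of $M$ tends weakly to $0$. Together these prove the convergence statement made after Theorem 1.

If $\rho(x_0)\ge\kappa$, the saddle points are uniformly non-degenerate and lie at distance at least $\pi t\kappa$ from the real axis. So $\omega_\pm$, $U$ and $\theta$ continue analytically to a disc of fixed radius around $x_0$, with uniform bounds.

### 4.2. The four saddle point contributions.

We first remove the denominator in (3.3), in the manner of [3]. Set
$$\mathcal F=e^{N(\phi_x(z)-\phi_y(w))}\,\mathbb E\hat D(z,w),\qquad \mathcal F_1=e^{N(\phi_x(z)-\phi_y(w))}\alpha(z,w),$$
where
$$\alpha(z,w)=\mathbb E\Big[\hat D(z,w)\Big(1-\frac tN\operatorname{tr}\frac1{(z-X)(w-X)}\Big)\Big].$$
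Differentiation gives
$$\frac tN(\partial_z+\partial_w)\mathcal F=(z-w)\mathcal F_1-(x-y)\mathcal F .\tag{4.3}$$
Divide by $z-w$ and integrate. The left side is a total derivative, so
$$(x-y)\tilde K(x,y)=\frac N{(2\pi i)^2t}\int_\Gamma dz\oint_\Sigma dw\ \mathcal F_1 .\tag{4.4}$$
The integrand is entire in $z$, and the contours may now cross. Given $x_0,y_0$ with density at least $\kappa$, we choose them as follows (compare [4]).

*The contour $\Gamma$* is the vertical line through $\omega_\pm(x_0)$. For real $x$,
$$\partial_\eta\operatorname{Re}\phi_x(\xi+i\eta)=\eta\Big(\int\frac{d\nu}{(\xi-s)^2+\eta^2}-\frac1t\Big).\tag{4.5}$$
On each half of $\Gamma$, therefore, $\operatorname{Re}\phi_{x_0}$ decreases as one moves away from the saddle point. The decrease is quadratic near the saddle point and at infinity.

*The contour $\Sigma$* consists of the curves $\xi\pm i\max(\eta(\xi),\pi t\kappa/2)$, $|\xi|\le2r$, closed by vertical segments. By (4.2) these curves are uniformly Lipschitz. By (4.5), along them
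$$\frac d{d\xi}\operatorname{Re}\phi_{y_0}=\frac{\operatorname{Re}H-y_0}{t}.$$
Moreover $\operatorname{Re}H$ increases with $\xi$: on the curved parts by Biane's result, and on the flat parts by (4.2). So $\operatorname{Re}\phi_{y_0}$ increases as one moves away from $\omega_\pm(y_0)$, quadratically at first. On the vertical segments it is at least its value at their ends, by (4.5).

Away from $[-r,r]$, Lemma 1 gives $|\alpha|\le e^{o(N)}$. On the part $|\operatorname{Im}z|\le\eta_1$ of $\Gamma$, we bound each factor of $\det(z-X)$ by its modulus at height $\eta_1$. This loses a factor $e^{N\eta_1^2/2t}$, which is harmless for small fixed $\eta_1$.

Hence, up to a term $O(e^{N(U(x_0)-U(y_0)-c)})$, the integral (4.4) may be restricted to short fixed arcs around the saddle points. This remains true for complex $x,y$ within a small distance $\delta$ of $x_0,y_0$. By (4.1),
$$(x-y)\,e^{-NU(x)}\tilde K(x,y)e^{NU(y)}=\frac1{2\pi i}\sum_{\epsilon,\epsilon'}c_{\epsilon\epsilon'}(x,y)\,e^{i\pi N(\epsilon\theta(x)-\epsilon'\theta(y))}+O(e^{-cN}),\tag{4.6}$$
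where $c_{\epsilon\epsilon'}$ is defined by the exact integral over the arcs through $\omega_\epsilon(x_0)$ and $\omega_{\epsilon'}(y_0)$.

These functions are analytic. They are also bounded. Indeed $\alpha$ is analytic and bounded near the saddle points, by Lemma 2. Keeping their endpoints fixed, deform the arcs so that they pass through $\omega_\epsilon(x)$ and $\omega_{\epsilon'}(y)$. Each integration then yields a factor $O(N^{-1/2})$, and the two together cancel the prefactor $N$.

### 4.3. Short distance behavior of the amplitudes.

If $x_0$ and $y_0$ are separated by a fixed distance, (1.3) follows from (4.6) on dividing by $x-y$. Otherwise, after decreasing $\delta$, we may take $x_0=y_0$.

For $x=y$, equation (4.3) says that
$$\frac Nt\,\mathcal F_1\,dz\wedge dw=-d\Big(\mathcal F\,\frac{d(z-w)}{z-w}\Big).$$
Apply Stokes' theorem to the product of two arcs. The outer boundary contributes $O(e^{-cN})$. If $\epsilon\ne\epsilon'$, the arcs are disjoint and there is no other term.

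If $\epsilon=\epsilon'$, the arcs cross once, transversally, at a point where $\mathcal F=1$. A small circle around this point contributes $2\pi i\epsilon$. The sign is that of the orientation of the map $(z,w)\mapsto z-w$, which is positive in the lower half plane. Thus
$$c_{\epsilon\epsilon'}(y,y)=\epsilon\,\delta_{\epsilon\epsilon'}+O(e^{-cN}).$$

Now set
$$b_{\epsilon\epsilon'}(x,y)=\frac{c_{\epsilon\epsilon'}(x,y)-c_{\epsilon\epsilon'}(y,y)}{2\pi i\,(x-y)} .$$
These functions are analytic and bounded on a smaller bidisc. The remainder in (1.3) is analytic, and its product with $x-y$ is exponentially small when $\delta$ is small. By the maximum principle, so is the remainder itself. This proves Theorem 1. ∎

## 5. Comparison with the sine process.

The inverse $x(u)$ of the unfolding map is analytic for $|u|\le cN$. On that domain,
$$\frac{\sqrt{x'(u)x'(v)}}{x(u)-x(v)}-\frac1{u-v}$$
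is analytic and $O(1/N)$. The factors $e^{\pm NU}$ cancel in all determinants. So by Theorem 1 the unfolded levels have a kernel $S+B$, with
$$B(u,v)=\frac1N\sum_{\epsilon,\epsilon'}\hat b_{\epsilon\epsilon'}(u,v)\,e^{i\pi(\epsilon u-\epsilon'v)}+\mathcal R(u,v).\tag{5.1}$$
The functions $\hat b_{\epsilon\epsilon'}=O(1)$ and $\mathcal R=O(e^{-cN})$ are analytic for $|u|,|v|\le c_1N$. Parts (a) and (b) of Theorem 2 use nothing else about the model.

### 5.1. A variational formula.

Let $\mathcal H=L^2(I)\oplus\mathbb C^n$. A continuous function defines an element of $\mathcal H$ through its restriction to $I$ and its values at $u_1,\dots,u_n$, and a kernel defines an operator in the same way. Let $\Pi$ be the projection onto $L^2(I)$. The series (1.2) is a Fredholm expansion:
$$J^I_N=(-1)^n\det\nolimits_{\mathcal H}(\Pi-S-B).$$

The self-adjoint operator $\mathcal A=\Pi-S$ is invertible. Indeed its block $1-S_I$ on $L^2(I)$ is positive definite, and the Schur complement of that block is negative definite. Hence
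$$J_N^I/J^I_{\sin}=\det(1-\mathcal A^{-1}B).\tag{5.2}$$

Let $PW\subset L^2(\mathbb R)$ be the space of functions with frequencies in $[-\pi,\pi]$. On $L^2(\mathbb R)$, the kernel $S$ is the projection onto $PW$. On $\mathcal H$ it equals $\iota\iota^*$, where $\iota:PW\to\mathcal H$ is restriction. Write $\|\cdot\|$ and $\|\cdot\|_I$ for the norms of $L^2(\mathbb R)$ and $L^2(I)$. We claim that
$$(f,\mathcal A^{-1}f)=\max\big\{\|f-p\|_I^2-\|p\|^2:\ p\in PW,\ p(u_i)=f(u_i)\text{ for all }i\big\}.\tag{5.3}$$

To see this, let $\chi=\mathcal A^{-1}f$ and $p_0=-\iota^*\chi$. Then $f=\Pi\chi+\iota p_0$. So $p_0$ is admissible, and it gives the value $\|\chi\|_I^2-\|p_0\|^2=(\chi,f)$. If we add to $p_0$ a function $p_1\in PW$ vanishing at the $u_i$, the linear terms cancel and the value changes by $\|p_1\|_I^2-\|p_1\|^2\le0$. This proves (5.3).

Define a seminorm $[f]$ as the infimum of $\max(\|p\|,\|q\|)$ over all pairs such that
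$$p\in PW,\quad p(u_i)=f(u_i);\qquad\qquad q\perp PW,\quad q=f\text{ on }I .$$
For such a pair, (5.3) is at least $-\|p\|^2$. It is at most $\|q\|^2$, because every $p'\in PW$ satisfies $\|f-p'\|_I^2\le\|q-p'\|^2=\|q\|^2+\|p'\|^2$. By polarization,
$$|(f_1,\mathcal A^{-1}f_2)|\le4\,[f_1]\,[f_2].\tag{5.4}$$
Note also that $[\bar f]=[f]$.

### 5.2. Estimates of the seminorm.

Put $\Lambda=1+L+n$. The constants in this subsection are absolute. In particular they do not depend on the positions of the $u_i$.

**Lemma 3.** *If $f$ is analytic and bounded by $1$ on $|u|\le2\Lambda$, then $[f]\le e^{C\Lambda}$.*

*Proof.* Take $q=(1-S)1_I(1-S_I)^{-1}f$. The smallest eigenvalue of $1-S_I$ is asymptotic to a constant times $\sqrt L\,e^{-\pi L}$ for large $L$ [18]. Hence $\|q\|\le e^{C\Lambda}$.

If $n=0$ take $p=0$. Otherwise let
$$\psi(u)=\Big(\frac{\sin(u/\Lambda)}{u/\Lambda}\Big)^n.$$
This function has exponential type at most $1$, and modulus at least $c^n$ on the disc. Take $p=\psi Q$, where $Q$ is the polynomial of degree $<n$ interpolating $f/\psi$ at the $u_i$:
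$$Q(u)=\frac1{2\pi i}\oint_{|z|=2\Lambda}\frac{f(z)}{\psi(z)}\Big(1-\prod_i\frac{u-u_i}{z-u_i}\Big)\frac{dz}{z-u}.$$
Since $|u_i|\le\Lambda$, we have $|Q(u)|\le C^n(1+|u|/\Lambda)^{n-1}$. Therefore $p\in PW$ and $\|p\|\le C^n\sqrt\Lambda$. ∎

The next lemma is the main point. A wave at the edge of the frequency band can be moved to either side of the edge almost without changing it on $I$.

**Lemma 4.** *Let $m=\lceil\Lambda\rceil$ and $h=C_1\Lambda$, where $C_1$ is a large absolute constant. For $|z|=2mh$, the functions $f_z^\pm(u)=e^{\pm i\pi u}/(z-u)$ satisfy $[f_z^\pm]\le C|z|^{-1/2}$.*

*Proof.* By conjugation it suffices to treat $f=f_z^+$. Define
$$\beta_\pm(u)=\Big(\frac u{u\pm ih}\Big)^m,\qquad k_\pm(u)=\frac{1-\beta_\pm(u)/\beta_\pm(z)}{z-u}.$$
The only pole of $k_\pm$ is at $\mp ih$.

We have $|\beta_\pm|\le1$ in the half plane $\pm\operatorname{Im}u\ge-h/2$, and $1/4\le|\beta_\pm|\le4$ for $|u|\ge mh$. Using the maximum principle in the disc $|u-z|\le|z|/2$, we obtain
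$$|k_\pm(u)|\le\frac C{|z|+|u|}\qquad(\pm\operatorname{Im}u\ge-h/2).$$
On horizontal lines in these half planes, $k_\pm$ therefore has $L^2$ norm at most $C|z|^{-1/2}$.

By the Paley–Wiener theorem, $k_+$ has only positive frequencies. So $q_0=e^{i\pi u}k_+$ is orthogonal to $PW$. Likewise
$$k_-(u)=\int_0^\infty\hat k(\tau)e^{-i\tau u}d\tau,\qquad\int_0^\infty|\hat k|^2e^{h\tau}d\tau\le\frac C{|z|}.$$
Let $p_0\in PW$ be $e^{i\pi u}$ times the part of this integral with $\tau\le2\pi$. Both $p_0$ and $q_0$ have norm at most $C|z|^{-1/2}$.

On the disc $|u|\le2\Lambda$ we have
$$|f-e^{i\pi u}k_\pm|\le\frac C{|z|}\,e^{2\pi\Lambda}\Big(\frac2{C_1-2}\Big)^m,\qquad|e^{i\pi u}k_--p_0|\le\frac C{|z|^{1/2}}\,e^{-\pi(C_1-6)\Lambda},$$
the second by the Cauchy–Schwarz inequality. Apply Lemma 3 to $f-p_0$ and to $f-q_0$. If $C_1$ is large enough, this corrects $(p_0,q_0)$ into an admissible pair for $f$, at a cost of at most $C|z|^{-1/2}$ in norm. ∎

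### 5.3. Proof of parts (a) and (b).

If $\Lambda\le c\sqrt N$, the radius $2mh\le4C_1\Lambda^2$ is less than $c_1N$. Represent each $\hat b_{\epsilon\epsilon'}$ by Cauchy's formula on circles of this radius, and $\mathcal R$ by Cauchy's formula on circles of radius $3\Lambda$. This expresses (5.1) as a superposition of kernels of rank one,
$$B(u,v)=\int f_\tau(u)\,\tilde f_\tau(v)\,d\mu(\tau).$$
By Lemmas 3 and 4,
$$\varepsilon:=4\int[f_\tau][\tilde f_\tau]\,|d\mu|\le\frac CN\,\frac{(2mh)^2}{2mh}+Ce^{C\Lambda-cN}\le C\frac{\Lambda^2}N .$$

By (5.4), $|\operatorname{tr}(\mathcal A^{-1}B)^k|\le\varepsilon^k$ for every $k\ge1$. For $c$ small we have $\varepsilon\le1/2$, and the logarithm of (5.2) has modulus at most $\sum_k\varepsilon^k/k\le2\varepsilon$. This proves (a).

For (b), suppose $L\le c_1N/2$ and use Cauchy's formula on circles of radius $c_1N$. On these circles $\|(z-\cdot)^{-1}\|_I\le C\sqrt L/N$, so $B$ has trace norm at most $CL/N$ on $L^2(I)$. The result follows from appendix 2.

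### 5.4. Optimality of the range.

Take $V(x)=x^2/2$, $A=0$, $N$ even and $x_0=0$. Let $E(s)$ be the probability that $[-s,s]$ contains no eigenvalue.

Separate the Hankel determinant for $E(s)$ into its even and odd parts, and substitute $\lambda^2=y+s^2$. This gives $E(s)=\text{const}\cdot e^{-N^2s^2/2}Z_+Z_-$, where
$$Z_\pm=\int_{0<y_1<\dots<y_{N/2}}\Delta(y)^2\prod_j(y_j+s^2)^{\pm1/2}e^{-Ny_j/2}\,dy_j .$$
If $\mathbb E_\pm$ are the corresponding averages, then
$$\frac{d}{d(s^2)}\log(Z_+Z_-)=\frac12(\mathbb E_+-\mathbb E_-)\sum_j\frac1{y_j+s^2}\le0 .$$
The sign follows from the FKG inequality. The density of $\mathbb E_-$ is log-supermodular, $\mathbb E_+$ is obtained from it by the increasing weight $\prod(y_j+s^2)$, and the observable is decreasing. Thus $e^{N^2s^2/2}E(s)$ is non-increasing.

Near $0$, $K(x,x)$ is $N$ times the semicircle density up to $O(1)$ [9]. So $\rho$ equals that density up to $O(1/N)$, and the unfolded length $L$ of $[-s,s]$ satisfies
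$$\frac{\pi^2L^2}8=\frac{N^2s^2}2-\frac{N^2s^4}{24}\big(1+O(s^2)\big)+O(Ns^2).$$
At $s=cN^{-1/2}$, (1.6) gives $e^{N^2s^2/2}E(s)\le CN^{-1/8}$. By monotonicity this holds for all larger $s$. For $\sqrt N\ll L\ll N$ we conclude that
$$\frac{J_N^I(\emptyset)}{J^I_{\sin}(\emptyset)}\le C\Big(\frac{L^2}N\Big)^{1/8}\exp\Big(-c\frac{L^4}{N^2}+C\frac{L^2}N\Big)\longrightarrow0 .$$
This proves (c) and completes the proof of Theorem 2. ∎

## 6. Conclusion.

For any confining polynomial potential and any bounded external field, the sine process describes the bulk levels on two ranges. Up to $o(\sqrt N)$ spacings, it gives the weight of each configuration of $o(\sqrt N)$ levels with vanishing relative error, and this range cannot be extended. Up to $o(N)$ spacings, it gives the probabilities of all events with vanishing absolute error.

The estimates are uniform in $A$. They therefore apply to any matrix of a chain, including the interior ones left open in [1], conditionally on neighbors of bounded norm. The conditional law is again of the form (1.1), with the neighbors included in the source; the unfolding then depends on them.

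We have bounded the amplitudes $b_{\epsilon\epsilon'}$ but have not computed them. Their values would be needed for the correlations at macroscopic distance and for the crossover at $L\sim\sqrt N$. Points where the density vanishes are not covered.

## Appendix 1. Bound on the coefficients $F_k$.

For $F_0=-N\operatorname{tr}V$, (3.1) is immediate. For $k\ge1$, Wick's theorem expresses $F_k$ as $1/2k$ times a sum over connected rooted maps with $k$ edges, where a map of genus $\gamma$ carries a factor $N^{2-2\gamma}$.

At each vertex one chooses a monomial of $V$ and distributes its uncontracted letters $Y$ among the corners. Each face then gives a normalized trace of a power of $Y$. There are at most $k+1$ vertices. So for $\|Y\|\le2r$, the sum over all these choices is at most $(Cr^d)^{k+1}$.

The gradient of $N^{-1}\operatorname{tr}Y^j$ is $jY^{j-1}/N$, and the total degree in $Y$ is at most $d(k+1)$. The same bound, with a larger $C$, therefore holds for $N$ times the operator norm of the gradient.

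It remains to bound the number $\mathcal N_\gamma(k)$ of rooted maps. We use the classical encoding by a spanning tree [19]. Choose such a tree, with $j$ edges, and walk around it from the root. The map is determined by:

- the positions of the $2j$ steps along the tree among the $2k$ steps of the walk;
- the plane tree itself, for which there are at most $4^j$ choices;
- the pairing of the other $2k-2j$ half-edges.

Contracting the tree shows that this pairing is a one-vertex map of genus $\gamma$. One-vertex maps weighted by $N^{-2\gamma}$ are counted by the moments of $W$. Hence
$$\sum_\gamma\frac{\mathcal N_\gamma(k)}{N^{2\gamma}}\le\sum_j\binom{2k}{2j}4^j\,\mathbb E\frac1N\operatorname{tr}W^{2k-2j}\le\mathbb E(2+\|W\|)^{2k}\le C^k\Big(1+\frac kN\Big)^k .$$
For $k\le r^2N$ this is at most $(Cr^2)^k$, and (3.1) follows.

## Appendix 2. Total variation and trace norm.

Suppose that $S$ and $S+B$ are trace class correlation kernels on $I$, with $0\le S\le1$. We show that the two point processes differ by at most $e^{4\|B\|_1}-1$ in total variation. Bounds of this kind are known for hermitian kernels (see [20] and references therein), but our $B$ need not be hermitian.

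Consider first finite matrices. Let $\mathsf a^*(f)$ and $\mathsf a(f)$ be fermionic creation and annihilation operators; both have norm $\|f\|$. For any matrix $K$, define a linear functional on the operators which conserve particle number by
$$\langle\mathsf a^*(g_1)\cdots\mathsf a^*(g_m)\,\mathsf a(f_m)\cdots\mathsf a(f_1)\rangle_K=\det\big((f_i,Kg_j)\big).$$
Its restriction to the occupation numbers is the determinantal measure with kernel $K$, which may be complex. For $K=S$ it is a quasi-free state, and has norm $1$.

A determinant is affine under perturbations of rank one. Expanding in cofactors gives
$$\langle O\rangle_{K+f(g,\,\cdot\,)}=\langle O\rangle_K+\big\langle\{\mathsf a^*(f),[\mathsf a(g),O]\}\big\rangle_K .$$
The functional thus changes by at most $4\|f\|\|g\|$ times its norm. Adding the terms of the singular value decomposition of $B$ one at a time, with singular values $s_j$, gives the bound
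$$\prod_j(1+4s_j)-1\le e^{4\|B\|_1}-1 .$$

In general, fix a finite partition of $I$. The numbers of points in its cells have the generating function $\det(1+K(\varphi-1))$, where $\varphi$ is constant on each cell. Compress both kernels to increasing finite dimensional subspaces with dense union, spanned by orthonormal functions each supported in one cell. The compressions converge in trace norm, so the bound passes to the joint laws of these numbers. Refining the partition gives the claim.
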